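\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\Di}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Co}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{C}[Th]{Corollary}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{R}[Th]{Remark}

\begin{document}

\title[Tensor Powers of $H^\infty$]{The Inequalities of Grothendieck and von Neumann Fail for Tensor Powers of $H^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Polydisk algebra, slice algebra, complemented subspace, Grothendieck's theorem, commuting contractions, von Neumann's inequality}
\subjclass[2020]{Primary 46E15, 47A13. Secondary 32A38, 46B03, 46J15}

\begin{abstract}
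We prove that every finite-dimensional Banach space embeds as a complemented subspace of the bidisk algebra, with an absolute bound. Consequently, Bourgain's version of Grothendieck's theorem fails for the polydisk algebras and for the slice algebras of $H^\infty$ in $N\ge2$ variables. Moreover, the Banach spaces $H^\infty(\Di^N)$, $N\ge2$, are all isomorphic, and they have neither the Dunford--Pettis nor the Grothendieck property. By a related construction we show that von Neumann's inequality for three commuting contractions does not hold with any constant: for polynomials of degree $k$ in one of the variables, the best constant is of order $\log k$.
\end{abstract}

\maketitle

\section{Formulation of Main Results}
\subsection{}
In this paper we study algebras of bounded holomorphic functions of several variables that are obtained from $H^\infty:=H^\infty(\Di)$ by taking tensor products. We show that two basic inequalities of the one-variable theory, those of Grothendieck and von Neumann, break down for these algebras. In each case this happens in the least number of variables that the classical theorems allow.

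Let $A(\Di^N)$ be the algebra of functions continuous on the closed unit polydisk and holomorphic inside, and let $M(H^\infty)$ be the maximal ideal space of $H^\infty$. The \emph{slice algebra} $S_N(H^\infty)$ consists of the continuous functions on $M(H^\infty)^N$ that belong to $H^\infty$ in each variable separately. Restriction to $\Di^N$ gives isometric inclusions
\begin{equation}\label{chain}
A(\Di^N)\subset H^\infty\otimes\cdots\otimes H^\infty\subset S_N(H^\infty)\subset H^\infty(\Di^N),
\end{equation}
where $\otimes$ is the completed injective tensor product.

Brudnyi \cite{Br1} developed a theory of Banach-valued holomorphic functions on $M(H^\infty)$ and deduced from it that the corona theorem passes to slice algebras: the maximal ideal space of $S_N(H^\infty)$ is $M(H^\infty)^N$. Runge and B\'ezout theorems on the polydisk followed in \cite{Br2}, \cite{BW}. So, as far as maximal ideals are concerned, $S_N(H^\infty)$ behaves as a product of $N$ copies of $H^\infty$ should. We ask whether the same is true of the algebras \eqref{chain} regarded as Banach spaces, or as algebras acting on Hilbert spaces. Our proofs do not depend on the results just quoted.

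All Banach spaces below are complex. Function spaces carry the supremum norm.

\subsection{}
By the work of Bourgain \cite{B1}, \cite{B2}, \cite{B3}, the space $H^\infty$ shares the main properties of $L^\infty$ that go back to Grothendieck. Its dual has cotype $2$, every operator $H^\infty\to\ell_1$ is $2$-summing, and every bounded bilinear form on $H^\infty$ factors through a Hilbert space. Also, $H^\infty$ has the \emph{Dunford--Pettis property} (weakly compact operators on it are completely continuous) and the \emph{Grothendieck property} (weak$^*$ convergent sequences in its dual converge weakly). We refer to \cite{DJT} for the terminology.

Much less has been known for $N\ge2$; see \cite{Pe}, \cite{K}, \cite{GK} for background. The algebra $A(\Di^N)$ is not isomorphic to $A(\Di)$ as a Banach space \cite{MP}. Bourgain proved that it has the Dunford--Pettis property \cite{B4} and that its isomorphic type determines $N$ \cite{B5}. As far as we know, it has remained open whether any of the properties listed above holds for $H^\infty(\Di^N)$, and whether the isomorphic type of this space determines $N$. These questions are answered by means of the following result.

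\begin{Th}\label{univ}
There is an absolute constant $C$ such that for every finite-dimensional Banach space $E$ there exist linear maps $J:E\to A(\Di^2)$ and $P:H^\infty(\Di^2)\to E$ with
\[
PJ=\id_E,\qquad \|J\|\le1,\qquad \|P\|\le C.
\]
\end{Th}

\begin{C}\label{groth}
Let $N\ge2$ and let $X$ be a closed subspace of $H^\infty(\Di^N)$ containing $A(\Di^N)$, e.g., any of the algebras \eqref{chain}. Then
\begin{itemize}
\item[(a)] $X^*$ has no finite cotype;
\item[(b)] for every $p<\infty$ there is a bounded operator $X\to\ell_1$ that is not $p$-summing;
\item[(c)] there is a bounded bilinear form on $X$ that does not factor through a Hilbert space, and hence has no bounded extension to $L^\infty(\T^N)$.
\end{itemize}
\end{C}

Let $(G_k)$ be a sequence of finite-dimensional spaces in which every term is repeated infinitely often, and such that every finite-dimensional space is $2$-isomorphic to some $G_k$. Following Johnson \cite{J}, put $C_\infty:=(\bigoplus_k G_k)_{\ell_\infty}$.

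\begin{Th}\label{iso}
For every $N\ge2$ the Banach space $H^\infty(\Di^N)$ is isomorphic to $C_\infty$, and so to $H^\infty(\Di^2)$. It contains a complemented copy of the dual of every separable Banach space. In particular, it has neither the Dunford--Pettis nor the Grothendieck property.
\end{Th}

\begin{R}
{\rm There is no conflict with \cite{B4}, \cite{B5}, because the properties considered there are not determined by finite-dimensional complemented subspaces. For instance, $(\bigoplus_n\ell_2^n)_{c_0}$ has the Dunford--Pettis property, while its bidual contains a complemented copy of $\ell_2$.}
\end{R}

\subsection{}
We now turn to operators on Hilbert space. For $N$ commuting contractions $T_1,\dots,T_N$ and a polynomial $f$, consider the inequality
\begin{equation}\label{vn}
\|f(T_1,\dots,T_N)\|\le c\,\sup_{\Di^N}|f|.
\end{equation}
It holds with $c=1$ for $N=1$ by von Neumann's theorem \cite{vN} and for $N=2$ by And\^o's theorem \cite{An}. Kaijser and Varopoulos \cite{V} and Crabb and Davie \cite{CD} showed that $c=1$ is not enough for $N=3$, and Varopoulos \cite{V} showed that no constant serves for all $N$ at once. Whether \eqref{vn} holds with some constant for a fixed $N\ge3$ is a well-known problem dating from that time; see \cite[Ch.~1]{Pi1} and \cite{Ha}. The strongest results known to us are the upper bounds of Hartz \cite{Ha}. He proved that \eqref{vn} holds with an absolute constant for homogeneous polynomials in three variables, and in general with a constant polylogarithmic in the degree.

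We show that no constant works for $N=3$, and hence for any $N\ge3$.

\begin{Th}\label{neumann}
Let $c_k$ be the least constant for which \eqref{vn} holds for all triples of commuting contractions and all polynomials $f(z_1,z_2,z_3)$ of degree at most $k$ in $z_3$. Then
\[
\tfrac1{32}\log(k+2)\le c_k\le 1+\log(k+1).
\]
The lower bound is realized by commuting nilpotent matrices.
\end{Th}

The new part is the lower bound. The upper bound follows by an argument of the kind used in \cite{Pel} and \cite{Ha}.

Recall that a holomorphic function $f$ on $\Di^N$ belongs to the \emph{Schur--Agler class} \cite{Ag} if $\|f(rT_1,\dots,rT_N)\|\le1$ for all commuting contractions $T_j$ and all $0<r<1$.

\begin{C}\label{agler}
\begin{itemize}
\item[(a)] There is a single triple of commuting contractions for which \eqref{vn} fails for every $c$. It is not jointly similar to a triple having a commuting unitary dilation.
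\item[(b)] There is $f\in A(\Di^3)$ no nonzero multiple of which belongs to the Schur--Agler class.
\item[(c)] For homogeneous polynomials in four variables, \eqref{vn} fails for every $c$.
\end{itemize}
\end{C}

\subsection{}
Both constructions use a feature that is absent in one variable: a function $F\in A(\Di^2)$ can vanish on the support of a measure $\nu$ on $\T^2$ that represents the origin. One can then repeat $F$ on many lacunary scales without increasing the norm, by switching on each copy only where the earlier copies are small. On the other hand, orthogonality in $L^2(\nu)$ forces an \emph{arbitrary} bounded holomorphic function to be almost constant on $\supp\nu$ at most of these scales. In this way the ideal of functions vanishing on $\supp\nu$ is transplanted into $A(\Di^2)$, see Theorem \ref{tool}. The proof of Theorem \ref{neumann} is an explicit Hilbert space version of this idea, and of the intervening sections it uses only subsection 2.1.

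Several ingredients are classical. Transference by lacunary substitutions is familiar from the theory of Hardy martingales, cf.\ \cite{B6}. The curves of subsection 3.2 are distinguished varieties \cite{AM}, defined through rational inner functions as in \cite{Kn}. The deduction of Theorem \ref{iso} from Theorem \ref{univ} follows ideas of Johnson \cite{J} and Wojtaszczyk \cite{W}. Triangular operator matrices with a Hankel corner, which we use in Section 6, go back to Foguel and Peller \cite{Pel} and were used by Pisier \cite{Pi2} to solve the Halmos problem.

\section{Lacunary Substitutions}
\subsection{}
Integrals over $\T$ or $\T^2$ in which no measure is indicated are taken with respect to normalized Lebesgue measure. The Fej\'er kernel
\[
K_d(\zeta):=\sum_{|j|\le d}\Bigl(1-\frac{|j|}{d+1}\Bigr)\zeta^j,\qquad\zeta\in\T,
\]
has integral $1$ and satisfies
\begin{equation}\label{fejer}
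0\le K_d\le d+1,\qquad \int K_d^2\ge\tfrac23(d+1),\qquad \sum_{\theta^{d+1}=1}K_d(\theta\zeta)=d+1.
\end{equation}
Comparing Fourier coefficients, one sees that for trigonometric polynomials $p$ and $h$
\begin{equation}\label{indep}
\int p(\zeta)h(\zeta^n)=\int p\cdot\int h\qquad\text{whenever}\quad\deg p<n.
\end{equation}

\subsection{}
Let $S\in\N$. We write points of $(\T^2)^S$ as $\mathbf z=(z_1,\dots,z_S)$, $z_t=(x_t,y_t)$. For $\alpha\in\Z^S$ the notation $\alpha\succeq0$ means that $\alpha=0$ or that the last nonzero coordinate of $\alpha$ is positive. Let $\mathcal A_S\subset C((\T^2)^S)$ be the closed span of the characters $\mathbf x^\alpha\mathbf y^\beta$ with $\alpha\succeq0$ and $\beta\succeq0$.

\begin{Lm}\label{transfer}
There are linear contractions $U_d:\mathcal A_S\to A(\Di^2)$ and $V_d:H^\infty(\Di^2)\to\mathcal A_S$, $d\in\N$, such that $V_dU_df\to f$ uniformly for every $f\in\mathcal A_S$.
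\end{Lm}
\begin{proof}
Put $r_t:=(2d+1)^{t-1}$. For $\alpha\in\Z^S$ with all $|\alpha_t|\le d$ let
\[
[\alpha]:=\sum_t\alpha_tr_t,\qquad \kappa(\alpha):=\prod_t\Bigl(1-\frac{|\alpha_t|}{d+1}\Bigr).
\]
The map $\alpha\mapsto[\alpha]$ is injective, and $[\alpha]\ge0$ if and only if $\alpha\succeq0$. Summing over such $\alpha$ and $\beta$, define
\begin{align*}
U_df(x,y)&:=\sum\kappa(\alpha)\kappa(\beta)\,\hat f(\alpha,\beta)\,x^{[\alpha]}y^{[\beta]},\\
V_dg(\mathbf z)&:=\sum\kappa(\alpha)\kappa(\beta)\,\hat g([\alpha],[\beta])\,\mathbf x^\alpha\mathbf y^\beta .
\end{align*}
These operators act between the stated spaces. The function $U_df$ is obtained from a Fej\'er mean of $f$ by substituting $x_t=x^{r_t}$, $y_t=y^{r_t}$, so $\|U_d\|\le1$. The number $V_dg(\mathbf z)$ is the integral of $g(x,y)$ against $\prod_tK_d(x_t\bar x^{r_t})K_d(y_t\bar y^{r_t})$. This kernel is nonnegative and has integral $1$, so $\|V_d\|\le1$. Finally, $V_dU_d$ is the Fej\'er operator applied twice.
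\end{proof}

\section{Functions Vanishing on the Support of a Representing Measure}
\subsection{}
A probability measure $\nu$ on $\T^2$ is called \emph{representing} if $\int f\,d\nu=f(0)$ for all $f\in A(\Di^2)$. For a finite-dimensional space $E$ and a linear map $G:E\to A(\Di^2)$ we write $\|G(z)\|:=\sup_{\|a\|\le1}|(Ga)(z)|$. This is a continuous function on $\bar\Di^2$.

The proof of Theorem \ref{univ} rests on the following result. Its point is that the conclusion does not involve $M$.

\begin{Th}\label{tool}
Let $\nu$ be a representing measure and let $E$ be a finite-dimensional space. Suppose that linear maps $J_0:E\to A(\Di^2)$ and $P_0:A(\Di^2)\to E$ satisfy $P_0J_0=\id_E$, $\|J_0\|\le1$, and
\begin{itemize}
\item[(A)] every $J_0a$ vanishes on $\supp\nu$ and on the axes $\{xy=0\}$;
\item[(B)] for some $C_0,M>0$ and all $f\in A(\Di^2)$,
\[
\|P_0f\|\le C_0\|f\|+M\|f-f(0)\|_{L^2(\nu)}.
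\]
\end{itemize}
Then there are linear maps $J:E\to A(\Di^2)$ and $P:H^\infty(\Di^2)\to E$ with $PJ=\id_E$, $\|J\|\le1$ and $\|P\|\le4C_0$.
\end{Th}
\begin{proof}
Fix an integer $S\ge(M/C_0)^2$. Put $\rho(z):=1-\|J_0(z)\|\in[0,1]$, so that $\rho=1$ on $\supp\nu$, and define
\begin{equation}\label{J1}
(J_1a)(\mathbf z):=\sum_{t=1}^S\rho(z_1)\cdots\rho(z_{t-1})\,(J_0a)(z_t).
\end{equation}
The Taylor series of $J_0a$ contains only monomials divisible by $xy$, so every term of \eqref{J1} belongs to $\mathcal A_S$. Moreover,
\[
|(J_1a)(\mathbf z)|\le\|a\|\sum_t\rho(z_1)\cdots\rho(z_{t-1})\bigl(1-\rho(z_t)\bigr)\le\|a\|.
\]

For $f\in\mathcal A_S$ let $f_t(z_1,\dots,z_t)$ be the integral of $f$ over $z_{t+1},\dots,z_S$ with respect to Lebesgue measure. Then $f_t(z_1,\dots,z_{t-1},\cdot)$ belongs to $A(\Di^2)$, and its value at the origin is $f_{t-1}(z_1,\dots,z_{t-1})$. (It suffices to check this on characters.) Since $\nu$ is representing, $(f_t)$ is a martingale with respect to the product measure $\nu^S$ as well. Hence
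\begin{equation}\label{energy}
\sum_{t=1}^S\|f_t-f_{t-1}\|_{L^2(\nu^S)}^2\le\|f\|^2.
\end{equation}
Define $P_1:\mathcal A_S\to E$ by
\[
P_1f:=\frac1S\sum_{t=1}^S\int P_0\bigl(f_t(z_1,\dots,z_{t-1},\cdot)\bigr)\,d\nu(z_1)\cdots d\nu(z_{t-1}).
\]
By (B), \eqref{energy} and the Cauchy--Schwarz inequality, $\|P_1\|\le C_0+M/\sqrt S\le2C_0$.

If $f=J_1a$, then $f_t$ is the sum of the first $t$ terms of \eqref{J1}. For $z_1,\dots,z_{t-1}\in\supp\nu$ this sum equals $(J_0a)(z_t)$. Thus $P_1J_1=\id_E$.

By Lemma \ref{transfer}, for large $d$ the operator $D:=P_1V_dU_dJ_1$ on $E$ satisfies $\|D-\id_E\|\le\frac12$. We take $J:=U_dJ_1$ and $P:=D^{-1}P_1V_d$.
\end{proof}

\subsection{}
Next we show that the functions vanishing on the support of a suitable representing measure imitate a bidisk algebra with any prescribed weight. By an \emph{admissible disk} we mean a map $\varphi=(\varphi^1,\varphi^2):\bar\Di\to\bar\Di^2$ whose components are automorphisms of $\Di$ with $\varphi^1/\varphi^2$ nonconstant. Note that $\varphi(\T)\subset\T^2$.

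\begin{Proposition}\label{weight}
Let $w$ be a positive continuous function on $\T^2$ and let $\Phi$ be a finite set of admissible disks. There exist an entire function $Q$ on $\Co^2$ and a representing measure $\nu$ with the following properties.
\begin{itemize}
\item[(a)] $|Q|\le w$ on $\T^2$, $Q=0$ on $\supp\nu$, and $Q\circ\varphi\not\equiv0$ for $\varphi\in\Phi$.
\item[(b)] If $f_n\in A(\Di^2)$, $\|f_n\|_{L^2(\nu)}\to0$ and $f_n\to f$ locally uniformly in $\Di^2$, then $f/Q$ is holomorphic in $\Di^2$.
\item[(c)] Let $f\in H^\infty(\Di^2)$ be such that $q:=f/Q$ is holomorphic in $\Di^2$. Let $\varphi\in\Phi$, and let $W\in A(\Di)$ have no zeros in $\bar\Di$ and satisfy $1/(w\circ\varphi)\le|W|$ on $\T$. Then
\[
|q(\varphi(\zeta))|\le21\,\|f\|\,|W(\zeta)|\qquad\text{for}\quad|\zeta|\le\tfrac12 .
\]
\end{itemize}
\end{Proposition}
\begin{proof}
Every real trigonometric polynomial on $\T^2$ has the form $\operatorname{Re}g(x,y)+\operatorname{Re}h(x,\bar y)$, where $g,h$ are polynomials and $h(0,\cdot)=0$. Approximate $\log w$ by such a function, and then replace $e^h$ by a long partial sum $H$ of the series $\sum h^n/n!$. We obtain polynomials $g$ and $H$ such that $H(0,\cdot)=1$, $H$ has no zeros in $\bar\Di^2$, and
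\begin{equation}\label{approxw}
\bigl|\log w(x,y)-\log|e^{g(x,y)}H(x,\bar y)|\bigr|\le\tfrac1{10}\quad\text{on}\quad\T^2.
\end{equation}
For an integer $L>\deg H$ put
\[
\widetilde H(x,\omega):=(x\omega)^L\,\overline{H(1/\bar x,1/\bar\omega)},\qquad\Theta:=\widetilde H/H .
\]
The polynomial $\widetilde H$ is divisible by $x\omega$, and $|\Theta|=1$ on $\T^2$. So $|\Theta(x,\omega)|\le|x\omega|$ on $\bar\Di^2$. For $\theta\in\T$ define
\[
Q_0(x,y):=y^L\bigl(H(x,1/y)-\theta\widetilde H(x,1/y)\bigr),\qquad Q:=\tfrac12e^{g-1/10}Q_0.
\]
The parameters $L$ and $\theta$ will be chosen in the proof of (c).

For $|x|\le1$, $Q_0(x,\cdot)$ is a polynomial of degree $L$ with leading coefficient $H(x,0)\ne0$. Denote its roots by $y_1(x),\dots,y_L(x)$. If $|x|<1$, they lie in $\Di$, because $|\Theta(x,1/y)|<1$ for $|y|\ge1$. If $|x|=1$, then $\Theta(x,\cdot)$ is a Blaschke product of degree $L$. It takes the value $\bar\theta$ at $L$ distinct points of $\T$, so the roots are distinct and lie on $\T$. In particular, the roots are distinct for all but finitely many $x\in\bar\Di$. Finally, $Q_0(0,y)=y^L$.

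Define $\nu$ by
\[
\int f\,d\nu:=\frac1L\int_\T\sum_{l=1}^Lf(x,y_l(x)),\qquad f\in C(\T^2).
\]
Clearly $Q=0$ on $\supp\nu$. For $f\in A(\Di^2)$ the function $\sum_lf(x,y_l(x))$ belongs to $A(\Di)$ and equals $Lf(0)$ at $x=0$. So $\nu$ is representing. Similarly, $\sum_l|f(x,y_l(x))|^2$ is continuous on $\bar\Di$ and subharmonic in $\Di$, whence
\[
\sum_l|f(x,y_l(x))|^2\le\frac{2L}{1-|x|}\,\|f\|_{L^2(\nu)}^2,\qquad|x|<1.
\]
It follows that the limit function $f$ in (b) vanishes at all points $(x,y_l(x))$, $x\in\Di$. The remainder in the Weierstrass division of $f$ by $Q_0$ is a polynomial in $y$ of degree less than $L$, and it has $L$ distinct roots for all but finitely many $x$. So it is zero, which proves (b).

By \eqref{approxw}, on $\T^2$ we have
\begin{equation}\label{loss}
0\le\log\frac{w}{|Q|}\le\frac15+\log2-\log|1-\theta\,\Theta(x,\bar y)|.
\end{equation}
Fix $\varphi\in\Phi$. On $\T$ consider the unimodular function
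\[
\Theta_\varphi:=\Theta(\varphi^1,\overline{\varphi^2})=(\varphi^1/\varphi^2)^L\,u,
\]
where $u$ is continuous and independent of $L$. Let $I_\varphi(\theta):=\int\log|1-\theta\Theta_\varphi|$. Expanding the logarithm in powers of $\theta$ gives
\[
\int_\T I_\varphi(\theta)^2=\frac12\sum_{n\ge1}\frac1{n^2}\Bigl|\int(\varphi^1/\varphi^2)^{nL}u^n\Bigr|^2 .
\]
The nonconstant real-analytic map $\varphi^1/\varphi^2:\T\to\T$ sends absolutely continuous measures to absolutely continuous ones. By the Riemann--Lebesgue lemma and dominated convergence, the right-hand side tends to $0$ as $L\to\infty$. We can therefore choose $L$ and $\theta$ so that $|I_\varphi(\theta)|\le\frac1{10}$ for all $\varphi\in\Phi$. Then \eqref{loss} gives
\begin{equation}\label{mean}
\int_\T\Bigl(\log\frac w{|Q|}\Bigr)\circ\varphi\le1,\qquad\varphi\in\Phi.
\end{equation}
In particular $Q\circ\varphi\not\equiv0$, and (a) is proved.

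The function $Q\circ\varphi$ is holomorphic near $\bar\Di$, so $Q\circ\varphi=BO$ with $B$ a finite Blaschke product and $O$ outer. In the situation of (c) the function $(f\circ\varphi)/B=(q\circ\varphi)\,O$ is holomorphic, hence bounded by $\|f\|$. On $\T$ we have
\[
-\log|O|\le\log|W|+\bigl(\log(w/|Q|)\bigr)\circ\varphi.
\]
The last term is nonnegative, so by \eqref{mean} its Poisson integral is at most $3$ for $|\zeta|\le\frac12$. Thus $1/|O(\zeta)|\le e^3|W(\zeta)|$ there, and (c) follows since $e^3<21$.
\end{proof}

\section{Proof of Theorem \ref{univ}}
\subsection{}
Every finite-dimensional space is $2$-isomorphic to a subspace of some $\ell_\infty^m$, so we may assume that $E\subset\ell_\infty^m$. Repeating each coordinate twice, we may also assume that $E$ contains no vector of the standard basis. Then the annihilator of $E$ lies in no coordinate hyperplane, and so it is spanned by vectors with all entries nonzero. Thus
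\[
E=\Bigl\{a\in\ell_\infty^m\,;\ \sum_{j=1}^m\gamma_{ij}a_j=0,\ 1\le i\le n\Bigr\},\qquad\text{where all}\quad\gamma_{ij}\ne0.
\]
Fix a linear projection $\Pi$ of $\ell_\infty^m$ onto $E$. There is a constant $c$ such that
\begin{equation}\label{proj}
\|a-\Pi a\|\le c\,\max_i\Bigl|\sum_j\gamma_{ij}a_j\Bigr|,\qquad a\in\ell_\infty^m.
\end{equation}
Below $\delta\in(0,\frac14)$ is a small parameter, and the constants implied in $O(\delta)$ depend only on the matrix $(\gamma_{ij})$ and on $\Pi$.

\subsection{}
We represent $E$ on a grid of disks, with one disk for each coordinate and one for each equation.

For $\zeta\in\Di$ put $\zeta^*:=\log\frac{1+\zeta}{1-\zeta}$. This maps $\Di$ conformally onto the strip $|\operatorname{Im}\zeta^*|<\pi/2$, with inverse $\zeta=\tanh(\zeta^*/2)$. Let $u:=\log3=(1/2)^*$, and define holomorphic functions $\xi,\eta:\Di^2\to\Di$ by
\[
\xi(x,y):=\tanh\frac{y^*-x^*}4,\qquad\eta(x,y):=\tanh\frac{x^*+y^*-2u}4 .
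\]
They extend continuously to the part of $\bar\Di^2$ where $x,y\ne\pm1$. For $s,t\in(0,1)$ define disks $\varphi_s$ and $\psi_t$ by
\begin{align*}
\varphi_s(\zeta)&:=(x,y),\quad\text{where}\quad x^*=u+\zeta^*-s^*,\quad y^*=u+\zeta^*+s^*;\\
\psi_t(\zeta)&:=(x,y),\quad\text{where}\quad x^*=u+t^*-\zeta^*,\quad y^*=u+t^*+\zeta^* .
\end{align*}
The components of each of these maps are automorphisms of $\Di$ vanishing at different points, so the disks are admissible. Moreover,
\begin{equation}\label{grid}
(\xi,\eta)(\varphi_s(\zeta))=(s,\zeta),\qquad(\xi,\eta)(\psi_t(\zeta))=(\zeta,t),\qquad\varphi_s(t)=\psi_t(s).
\end{equation}

Choose distinct points $s_1,\dots,s_m\in(0,\delta)$ and distinct points $t_1,\dots,t_n\in(0,\delta)$. Let $\Gamma_j$ be the exponential of a polynomial, chosen so that $\Gamma_j(t_i)=\gamma_{ij}$ for all $i$. Put
\[
W_j(\zeta):=\Gamma_j(\zeta)\prod_{l\ne j}(s_j-s_l),\qquad\chi(x,y):=\tfrac14xy(1-x^2)(1-y^2).
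\]
The functions $W_j$ have no zeros, and $|\chi|\le1$ on $\bar\Di^2$. Define $G:E\to A(\Di^2)$ by
\[
Ga:=\chi\cdot\sum_{j=1}^ma_j\,\Gamma_j(\eta)\prod_{l\ne j}(\xi-s_l).
\]
The factor $\chi$ makes $Ga$ continuous on $\bar\Di^2$ and zero on the axes. By \eqref{grid} and the equations defining $E$,
\begin{align}
(Ga)(\varphi_{s_j}(\zeta))&=\chi(\varphi_{s_j}(\zeta))\,W_j(\zeta)\,a_j,\label{var}\\
(Ga)(\psi_{t_i}(\zeta))&=\chi(\psi_{t_i}(\zeta))\sum_j\gamma_{ij}a_j\Bigl(\prod_{l\ne j}(\zeta-s_l)-\zeta^{m-1}\Bigr).\notag
\end{align}
Hence $\|G\circ\varphi_{s_j}\|\le|W_j|$ and $\|G\circ\psi_{t_i}\|=O(\delta)$ on $\bar\Di$. Take $0<\varepsilon\le\delta$ smaller than the minimum of every $|W_j|$ on $\bar\Di$, and put $w(z):=1/(\|G(z)\|+\varepsilon)$. Then on $\T$
\begin{equation}\label{wbounds}
1/(w\circ\varphi_{s_j})\le2|W_j|,\qquad1/(w\circ\psi_{t_i})=O(\delta).
\end{equation}

\subsection{}
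Now we prove Theorem \ref{univ}.
\begin{proof}
Let $Q$ and $\nu$ be given by Proposition \ref{weight} for this weight $w$ and the disks $\varphi_{s_j}$, $\psi_{t_i}$. Put $J_0a:=Q\cdot Ga$. Then $\|J_0\|\le1$, and condition (A) of Theorem \ref{tool} holds.

Choose $\zeta_j$ with $|\zeta_j|<\delta$ such that $Q$ does not vanish at $p_j:=\varphi_{s_j}(\zeta_j)$. We have $p_j=(\frac12,\frac12)+O(\delta)$, so $\chi(p_j)=\frac9{256}+O(\delta)$. For small $\delta$ define $R:H^\infty(\Di^2)\to\ell_\infty^m$ and $P_0:H^\infty(\Di^2)\to E$ by
\[
(Rf)_j:=\frac{f(p_j)-f(0)}{Q(p_j)\,\chi(p_j)\,W_j(\zeta_j)},\qquad P_0:=\Pi R.
\]
By \eqref{var}, $RJ_0a=a$, and so $P_0J_0=\id_E$.

Suppose that $\|f\|\le1$ and that $q:=(f-f(0))/Q$ is holomorphic in $\Di^2$. Put $g_j:=(q\circ\varphi_{s_j})/W_j$, so that $(Rf)_j=g_j(\zeta_j)/\chi(p_j)$. By Proposition \ref{weight}(c) and \eqref{wbounds},
\[
|g_j(\zeta)|\le84,\qquad q(\psi_{t_i}(\zeta))=O(\delta)\qquad\text{for}\quad|\zeta|\le\tfrac12 .
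\]
From $\varphi_{s_j}(t_i)=\psi_{t_i}(s_j)$ and the residue theorem we get
\[
\sum_j\gamma_{ij}\,g_j(t_i)=\sum_j\frac{q(\psi_{t_i}(s_j))}{\prod_{l\ne j}(s_j-s_l)}
=\frac1{2\pi\sqrt{-1}}\oint_{|\zeta|=1/2}\frac{q(\psi_{t_i}(\zeta))}{\prod_l(\zeta-s_l)}\,d\zeta=O(\delta).
\]
The Cauchy estimates give $g_j(t_i)-g_j(\zeta_j)=O(\delta)$. Consequently
\[
\|Rf\|\le84\cdot\tfrac{256}9+O(\delta),\qquad\sum_j\gamma_{ij}(Rf)_j=O(\delta).
\]
In view of \eqref{proj}, we can fix $\delta$ so small that $\|P_0f\|\le2400$ for all such $f$.

We claim that condition (B) of Theorem \ref{tool} holds with $C_0=2500$ and some $M$. If not, there are $f_k\in A(\Di^2)$ with $\|f_k\|=1$ and
\[
\|P_0f_k\|>2500+k\,\|f_k-f_k(0)\|_{L^2(\nu)},\qquad k\in\N.
\]
Since $P_0$ is bounded, $\|f_k-f_k(0)\|_{L^2(\nu)}\to0$. A subsequence of $(f_k)$ converges locally uniformly to some $f$ with $\|f\|\le1$. By Proposition \ref{weight}(b), $(f-f(0))/Q$ is holomorphic, so $\|P_0f\|\le2400$. But $P_0$ involves only finitely many evaluations at points of $\Di^2$, whence $\|P_0f\|\ge2500$. This contradiction proves the claim.

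Theorem \ref{tool} now gives the required maps, with $\|P\|\le10^4$ for subspaces of $\ell_\infty^m$ and $\|P\|\le2\cdot10^4$ in general.
\end{proof}

\section{Proofs of Corollary \ref{groth} and Theorem \ref{iso}}
\begin{proof}[Proof of Corollary \ref{groth}]
Regard functions of two variables as functions of $N$ variables, and compose $P$ with restriction to $\Di^2\times\{0\}$. Then Theorem \ref{univ} holds with $X$ in place of both $A(\Di^2)$ and $H^\infty(\Di^2)$. Let $J_1,P_1$ correspond to $E=\ell_1^n$, and $J_2,P_2$ to $E=\ell_\infty^n$.

(a) Since $J_1^*P_1^*=\id$, the space $X^*$ contains the spaces $\ell_\infty^n$ uniformly.

(b) Otherwise the closed graph theorem gives $\pi_p(v)\le c\|v\|$ for all $v:X\to\ell_1$. Taking $v=P_1$, we find that the identities of the spaces $\ell_1^n$ have bounded $p$-summing norms. This contradicts the Dvoretzky--Rogers theorem.

(c) The operator $v:=P_2^*P_1:X\to X^*$ has norm at most $C^2$, and $J_2^*vJ_1$ is the identity of $\ell_1^n$. So the norm $\gamma_2(v)$ of factorization through a Hilbert space is at least $\sqrt n$. By the closed graph theorem, some operator $X\to X^*$ has no such factorization. The last assertion follows from Grothendieck's theorem for $L^\infty$.
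\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
First we show that $C_\infty$ is isomorphic to a complemented subspace of $H^\infty(\Di^2)$, and hence of $H^\infty(\Di^N)$. Let $J_k,P_k$ be given by Theorem \ref{univ} for $E=G_k$, and let $\varepsilon:=1/(4C)$. Choose $r_k<1$ so that
\[
|(J_ka)(r_kx,r_ky)-(J_ka)(x,y)|\le\varepsilon\|a\|\quad\text{on}\quad\Di^2,\qquad a\in G_k.
\]
Take points $\zeta_k\in\T$ with pairwise disjoint neighbourhoods $O_k$ in $\bar\Di$. Let $h_k(x)$ be a power of $(1+\bar\zeta_kx)/2$ so high that $|h_k|\le2^{-k}\varepsilon$ outside $O_k$. Let $\tau_k$ be an automorphism of $\Di$ mapping $\{|x|\le r_k\}$ into $\{x\in O_k\,;\,|1-h_k(x)|\le\varepsilon\}$. For $a=(a_k)\in C_\infty$ and $f\in H^\infty(\Di^2)$ put
\[
(Ja)(x,y):=\sum_kh_k(x)\,(J_ka_k)(\tau_k^{-1}(x),y),\qquad(Pf)_k:=P_k\bigl(f(\tau_k(r_kx),r_ky)\bigr).
\]
Since $\sum_k|h_k|\le2$, both operators are bounded. The function $(Ja)(\tau_k(r_kx),r_ky)$ differs from $J_ka_k$ by at most $3\varepsilon\|a\|$. So $\|PJ-\id\|\le\frac34$, and $PJ$ is invertible, as required.

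Next we recall Johnson's argument that $Y^*$ is isomorphic to a complemented subspace of $C_\infty$ whenever $Y$ is separable. Let $Y_1\subset Y_2\subset\cdots$ be finite-dimensional subspaces with dense union. Restriction maps $Y^*$ into $(\bigoplus_kY_k^*)_{\ell_\infty}$, and the pointwise limit along a free ultrafilter is a contractive left inverse. This sum is isomorphic to the part of $C_\infty$ corresponding to a subset of the indices, which is complemented.

Hence $X:=H^\infty(\Di^N)$ contains a complemented copy of every such $Y^*$. Also, $X$ is itself the dual of a separable space, being weak$^*$ closed in $L^\infty(\T^N)$. Thus each of $X$ and $C_\infty$ is isomorphic to a complemented subspace of the other. Since $C_\infty\cong\ell_\infty(C_\infty)$, Pe\l czy\'nski's decomposition method gives $X\cong X\oplus C_\infty\cong C_\infty$.

Finally, the Dunford--Pettis and Grothendieck properties pass to complemented subspaces. The first fails for $\ell_2$ and the second for $\ell_1$.
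\end{proof}

\section{Proofs of Theorem \ref{neumann} and Corollary \ref{agler}}
\subsection{}
Fix $k\ge0$ and put $S:=4(k+1)^2$. In this section $s,t\in\{1,\dots,S\}$ and $m\in\{0,\dots,k\}$.

\begin{Lm}\label{data}
There exist positive integers $n_1<\dots<n_S$ and $e_1,\dots,e_S$, nonnegative trigonometric polynomials $\nu$ and $\sigma_{tm}$ on $\T$ with integral $1$, and algebraic polynomials $\phi_{tm}$ of degree at most $2n_t+1$, such that
\begin{itemize}
\item[(a)] $\sum_{t,m}|\phi_{tm}|\le\frac52$ on $\T$;
\item[(b)] $\int\phi_{tm}\,\zeta^{-e_t}\sigma_{tm}\ge\frac13$;
\item[(c)] for every algebraic polynomial $p$ of degree at most $n_t$,
\[
\int|p|^2\sigma_{tm}\le(k+1)\int|p|^2\nu,\qquad\int|p|^2\sigma_{sm}=\int|p|^2\nu\quad\text{if}\quad s>t.
\]
\end{itemize}
\end{Lm}
\begin{proof}
Let $\rho_0(\zeta):=1-\frac12|1-\zeta|$. Choose $d>k$ so large that the Fej\'er mean $\rho:=\rho_0*K_d$ satisfies $|\rho-\rho_0|\le\frac1{4S}$. Then $0\le\rho\le1$ and
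\begin{equation}\label{rho}
\int\rho K_d\ge\int\rho_0K_d-\frac1{4S}=\rho(1)-\frac1{4S}\ge1-\frac1{2S}.
\end{equation}
Put $r:=16d$. We repeatedly use the following fact.
\begin{itemize}
\item[$(*)$] If $h_0,\dots,h_{j-1}$ are trigonometric polynomials of degree at most $2d$, then $\prod_{i<j}h_i(\zeta^{r^i})$ has degree less than $r^j/4$.
\end{itemize}
Let $a_t:=r^{2t-2}$, $b_t:=r^{2t-1}$, $e_t:=b_t/4$, $n_t:=3b_t/4$ and $\theta:=\exp\bigl(2\pi\sqrt{-1}/(k+1)\bigr)$. Define $\nu_0:=1$ and
\begin{align*}
\nu_t&:=\prod_{s\le t}K_d(\zeta^{b_s}),&\nu&:=\nu_S,\\
\sigma_{tm}&:=K_k(\theta^m\zeta^{a_t})\,\nu_{t-1},&\psi_{tm}&:=\frac{K_k(\theta^m\zeta^{a_t})}{k+1}\prod_{s<t}\rho(\zeta^{b_s}),
\end{align*}
and finally
\[
\phi_{tm}:=\zeta^{e_t}(1-\zeta^{b_t})\,\psi_{tm}.
\]
By $(*)$ and \eqref{indep}, the functions $\nu$ and $\sigma_{tm}$ have integral $1$. Also $\deg\psi_{tm}<b_t/4$, so the spectrum of $\phi_{tm}$ lies in $[0,3b_t/2]=[0,2n_t]$.

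(a) Write $\rho_s:=\rho(\zeta^{b_s})$. By \eqref{fejer}, $\sum_m\psi_{tm}=\rho_1\cdots\rho_{t-1}$. Also $|1-\zeta^{b_t}|\le2(1-\rho_t)+\frac1{2S}$. Hence
\[
\sum_{t,m}|\phi_{tm}|\le2\sum_t\rho_1\cdots\rho_{t-1}(1-\rho_t)+\frac12\le\frac52 .
\]

(b) By $(*)$, $\psi_{tm}\sigma_{tm}$ has degree less than $b_t$. So \eqref{indep}, \eqref{fejer} and \eqref{rho} give
\[
\int\phi_{tm}\zeta^{-e_t}\sigma_{tm}=\int\psi_{tm}\sigma_{tm}=\frac{\int K_k^2}{k+1}\Bigl(\int\rho K_d\Bigr)^{t-1}\ge\frac23\cdot\frac12 .
\]

(c) Let $\deg p\le n_t$. For $s\ge t$ the degree of $|p|^2\nu_{s-1}$ is less than $n_t+b_s/4\le b_s$. So \eqref{indep} gives $\int|p|^2\nu_s=\int|p|^2\nu_{s-1}$, and therefore
\[
\int|p|^2\nu_{s-1}=\int|p|^2\nu\qquad\text{for all}\quad s\ge t.
\]
The first assertion follows because $\sigma_{tm}\le(k+1)\nu_{t-1}$. If $s>t$, the degree of $|p|^2\nu_{s-1}$ is less than $n_t+a_s/4<a_s$. Then \eqref{indep} gives $\int|p|^2\sigma_{sm}=\int|p|^2\nu_{s-1}$, which proves the second assertion.
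\end{proof}

\subsection{}
Every polynomial $p(z_1,z_2,z_3)$ can be written uniquely as
\[
p=\sum_{n,i\ge0}z_1^n\,p_{n,i}(z_2/z_1)\,z_3^i,\qquad\deg p_{n,i}\le n.
\]
Let $p^{[n]}$ denote the part of $p$ that is homogeneous of degree $n$ in $(z_1,z_2)$. Multiplication by $z_1$, $z_2$, $z_3$ acts on the coefficients by
\[
(z_1p)_{n+1,i}=p_{n,i},\qquad(z_2p)_{n+1,i}=\zeta\,p_{n,i},\qquad(z_3p)_{n,i+1}=p_{n,i}.
\]
Let $\mathcal H$ be the quotient of $\Co[z_1,z_2,z_3]$ by the ideal generated by $z_3^{k+1}$ and the monomials of degree $n_S+1$ in $z_1,z_2$. An element of $\mathcal H$ is determined by its coefficients $p_{n,i}$ with $n\le n_S$ and $i\le k$.

To define a norm on $\mathcal H$ we use the weights from Schur's proof of Hilbert's inequality,
\[
\kappa_{ij}:=\frac1{i+j+1}\sqrt{\frac{i+1/2}{j+1/2}},\qquad i,j\ge0.
\]
They satisfy $\sqrt{\kappa_{ij}\kappa_{ji}}=1/(i+j+1)$. By convexity of the integrand, with $a=i+\frac12$,
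\[
\sum_{j\ge0}\kappa_{ij}\le\int_0^\infty\frac{\sqrt a\,dv}{(a+v)\sqrt v}=\pi.
\]
For $0\le i\le k$ and $0\le n\le n_S$ define the nonnegative functions
\begin{align*}
\tau_{t,i}&:=\sum_{j=0}^{k-i}\kappa_{ij}\,\sigma_{t,i+j}+\Bigl(\pi-\sum_{j=0}^{k-i}\kappa_{ij}\Bigr)\nu,\\
\mu_{n,i}&:=\frac{k+1-i}{k+1}\,\nu+\frac1S\sum_{t\,:\,n_t\ge n}\tau_{t,i},
\end{align*}
and for $p\in\mathcal H$ put
\[
\|p\|^2:=\sum_{n,i}\int|p_{n,i}|^2\mu_{n,i},\qquad\Delta(p)^2:=\frac1S\sum_{t,i}\int|p_{n_t,i}|^2\tau_{t,i}.
\]
This makes $\mathcal H$ a finite-dimensional Hilbert space in which $\|1\|^2=1+\pi$.

\begin{Lm}\label{contr}
For all $p\in\mathcal H$,
\[
\|z_jp\|^2+\Delta(p)^2\le\|p\|^2\quad(j=1,2),\qquad\|z_3p\|\le\|p\|.
\]
\end{Lm}
\begin{proof}
For $n<n_S$ the difference $\mu_{n,i}-\mu_{n+1,i}$ equals $\tau_{t,i}/S$ if $n=n_t$, and equals $0$ otherwise. Also $\mu_{n_S,i}\ge\tau_{S,i}/S$. This gives the first inequality.

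For the second, it suffices to show that $\int|h|^2\mu_{n,i+1}\le\int|h|^2\mu_{n,i}$ for $i<k$ and all polynomials $h$ of degree at most $n$. Let $t$ be the least index with $n_t\ge n$. By Lemma \ref{data}(c), for every $0\le i\le k$,
\[
0\le\int|h|^2\tau_{t,i}\le\pi(k+1)\int|h|^2\nu,\qquad\int|h|^2\tau_{s,i}=\pi\int|h|^2\nu\quad\text{if}\quad s>t.
\]
So the terms with $s>t$ cancel in the difference, and by the choice of $S$
\[
\int|h|^2(\mu_{n,i}-\mu_{n,i+1})\ge\Bigl(\frac1{k+1}-\frac{\pi(k+1)}S\Bigr)\int|h|^2\nu\ge0.\qedhere
\]
\end{proof}

Define a linear functional on $\Co[z_1,z_2,z_3]$ by
\[
\Lambda(f):=\frac1S\sum_{t,m}\frac1{m+1}\int f_{2n_t+1,m}\,\zeta^{-e_t}\sigma_{tm}.
\]
It vanishes on multiples of $z_3^{k+1}$. Therefore
\[
B_j(p,q):=\sum_t\Lambda\bigl(z_j\,p^{[n_t]}q^{[n_t]}\bigr),\qquad j=1,2,
\]
are well-defined bilinear forms on $\mathcal H$. By the Cauchy--Schwarz inequality,
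\begin{equation}\label{corner}
|B_j(p,q)|\le\frac1S\sum_t\sum_{i+l\le k}\sqrt{\kappa_{il}\kappa_{li}}\int|p_{n_t,i}|\,|q_{n_t,l}|\,\sigma_{t,i+l}\le\Delta(p)\Delta(q).
\end{equation}

\subsection{}
\begin{proof}[Proof of Theorem \ref{neumann}]
Let $\mathcal H^*$ be the Hilbert space of linear functionals on $\mathcal H$. On the orthogonal sum $\mathcal H\oplus\mathcal H^*$ define
\begin{align*}
T_j(p,\ell)&:=\bigl(z_jp,\ q\mapsto\ell(z_jq)+B_j(p,q)\bigr),\qquad j=1,2,\\
T_3(p,\ell)&:=\bigl(z_3p,\ q\mapsto\ell(z_3q)\bigr).
\end{align*}
These operators are block triangular with nilpotent diagonal blocks, so they are nilpotent.

\emph{They are contractions.} For $T_3$ this follows from Lemma \ref{contr}. For $j=1,2$ that lemma and \eqref{corner} give
\[
|\ell(z_jq)+B_j(p,q)|\le\|\ell\|\,\|z_jq\|+\Delta(p)\Delta(q)\le\bigl(\|\ell\|^2+\Delta(p)^2\bigr)^{1/2}\|q\|.
\]
Hence $\|T_j(p,\ell)\|^2\le\|z_jp\|^2+\Delta(p)^2+\|\ell\|^2\le\|p\|^2+\|\ell\|^2$.

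\emph{They commute.} Since $B_j(z_3p,q)=B_j(p,z_3q)$, the operator $T_3$ commutes with $T_1$ and $T_2$. The second component of $T_1T_2(p,\ell)$ sends $q$ to $\ell(z_1z_2q)+B_2(p,z_1q)+B_1(z_2p,q)$, that is, to
\[
\ell(z_1z_2q)+\sum_t\Lambda\Bigl(z_1z_2\bigl(p^{[n_t]}q^{[n_t-1]}+p^{[n_t-1]}q^{[n_t]}\bigr)\Bigr).
\]
The same expression is obtained for $T_2T_1$.

\emph{They represent $\Lambda$.} For a polynomial $f$ let $\ell_f$ be the second component of $f(T_1,T_2,T_3)(1,0)$. We claim that $\ell_f(1)=\Lambda(f)$. Indeed, if $f=z_{j_1}\cdots z_{j_D}z_3^i$ with $j_1,\dots,j_D\in\{1,2\}$, then
\[
\ell_f(1)=\sum_{l=1}^DB_{j_l}\bigl(z_{j_{l+1}}\cdots z_{j_D}z_3^i,\ z_{j_1}\cdots z_{j_{l-1}}\bigr).
\]
The $l$th term equals $\Lambda(f)$ if $D-l=l-1=n_t$ for some $t$, and it vanishes otherwise. If $D=2n_t+1$ for some $t$, there is exactly one such $l$. If not, there is none, and $\Lambda(f)=0$ as well. This proves the claim, and consequently
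\begin{equation}\label{lower}
|\Lambda(f)|\le\|1\|^2\,\|f(T_1,T_2,T_3)\|=(1+\pi)\,\|f(T_1,T_2,T_3)\|.
\end{equation}

Now take
\[
F(z_1,z_2,z_3):=\sum_{t,m}z_1^{2n_t+1}\,\phi_{tm}(z_2/z_1)\,z_3^m .
\]
This is a polynomial of degree at most $k$ in $z_3$. By Lemma \ref{data}(a), $|F|\le\frac52$ on $\T^3$ and hence on $\Di^3$. By Lemma \ref{data}(b),
\[
\Lambda(F)\ge\frac13\sum_{m=0}^k\frac1{m+1}\ge\frac13\log(k+2).
\]
Together with \eqref{lower} this yields
\[
c_k\ge\frac{2\log(k+2)}{15(1+\pi)}\ge\frac{\log(k+2)}{32}.
\]

For the upper bound let $v(\zeta)=\sum_{j\le k}v_j\zeta^j$ be the Taylor polynomial of $(1-\zeta)^{-1/2}$. The coefficients of $v^2$ up to degree $k$ equal $1$, and $v_j^2\le1/(j+1)$. If $T_1,T_2,T_3$ are any commuting contractions and $f$ has degree at most $k$ in $z_3$, then
\[
f(T_1,T_2,T_3)=\int_\T v(\bar\zeta T_3)\,f(T_1,T_2,\zeta)\,v(\bar\zeta T_3).
\]
By And\^o's theorem the middle factor has norm at most $\sup_{\Di^3}|f|$. For a unit vector $h$, both $\int\|v(\bar\zeta T_3)h\|^2$ and $\int\|v(\bar\zeta T_3)^*h\|^2$ are at most $\sum_jv_j^2$. So the Cauchy--Schwarz inequality gives $c_k\le\sum_jv_j^2\le1+\log(k+1)$.
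\end{proof}

\begin{proof}[Proof of Corollary \ref{agler}]
Let $T^{(k)}$ be the triple constructed above.

(a) Take $\bigoplus_kT^{(k)}$. A triple jointly similar to one with a commuting unitary dilation satisfies \eqref{vn} with some $c$.

(b) Since $T^{(k)}$ is nilpotent, $f\mapsto f(T^{(k)})$ is a bounded operator on $A(\Di^3)$, and the norms of these operators tend to infinity. By the uniform boundedness principle, $\sup_k\|f(T^{(k)})\|=\infty$ for some $f\in A(\Di^3)$. It remains to note that $f(rT^{(k)})\to f(T^{(k)})$ as $r\to1$.

(c) Homogenize $F$ by means of a fourth variable, which does not change its supremum norm, and take the identity as the fourth operator.
\end{proof}

\section{Further Results}
Theorem \ref{iso} extends to branched coverings of the polydisk. Let $\Omega$ be a connected complex manifold admitting a proper holomorphic map with finite fibres onto $\Di^N$, $N\ge2$. By the Ahlfors theorem, every product of at least two finite bordered Riemann surfaces is of this kind. Pullback embeds $H^\infty(\Di^N)$ into $H^\infty(\Omega)$, and averaging over the fibres is a contractive left inverse. Since $H^\infty(\Omega)$ is the dual of a separable space, the proof of Theorem \ref{iso} gives $H^\infty(\Omega)\cong C_\infty$.

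Finally, let $c'_n$ be the best constant in \eqref{vn} for $N=3$ and polynomials of total degree at most $n$. In Lemma \ref{data} one can take $d=O(S^2)$, because $\rho_0$ is a Lipschitz function. The total degree of $F$ is then at most $(16d)^{2S}$, which is $\exp O\bigl((k+1)^3\bigr)$. Hence, for some absolute constant $c>0$ and all large $n$,
\[
c\log\log n\le c'_n\le1+\log(n+1).
\]
We do not know the exact order of $c'_n$.

\end{document}
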